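\documentclass[notitlepage,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\Z{\mathcal{Z}}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\weak{\rightharpoonup}
\def\loc{{\rm loc}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{\vspace{-10mm}\Large Supercritical absorption for the polyharmonic operator:\\
singular minimizers, finite time blow-up\\ and a threshold for regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
We consider the operator $(-\Delta)^mu+|u|^{p-1}u$, which is the gradient of a strictly
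convex energy. For every $m\ge3$ and $p>1$, in all large dimensions, we prove that the
Dirichlet problem with smooth data may have no bounded solution, and that the parabolic
flow blows up in finite time for some real, smooth, compactly supported initial data.
We also give an explicit condition for interior regularity in the elliptic problem, which
is necessary and sufficient for complex valued solutions. For real solutions, $p=3$ and
$m$ large, the last regular dimension is exactly $4m+12$.
\end{abstract}

{\footnotesize
\noindent{\bf Contents}

\noindent Introduction \dotfill \pageref{S:intro}

\noindent\ref{S:EF}\quad The Emden-Fowler transform \dotfill \pageref{S:EF}

\noindent\ref{S:BR}\quad Breaking regularity \dotfill \pageref{S:BR}

\noindent\ref{S:BU}\quad Blow-up \dotfill \pageref{S:BU}

\noindent\ref{S:reg}\quad Regularity \dotfill \pageref{S:reg}

\noindent Appendix A: Auxiliary results and open problems \dotfill \pageref{S:app}

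\noindent References \dotfill \pageref{References}
\par}

\section*{Introduction}\label{S:intro}

This paper is concerned with the elliptic equation
\begin{equation}\label{eq:E}
(-\Delta)^mu+|u|^{p-1}u=f\quad\textrm{in }\Omega\subseteq\R^n
\end{equation}
and with the Cauchy problem
\begin{equation}\label{eq:P}
u_t+(-\Delta)^mu+|u|^{p-1}u=0\quad\textrm{in }(0,T)\times\R^n,\qquad u(0)=u_0,
\end{equation}
where $m\ge1$ is an integer and $p>1$. Functions are real valued unless we say otherwise.
A weak solution of (\ref{eq:E}) is a distributional solution in
$H^m_\loc\cap L^{p+1}_\loc(\Omega)$.

The nonlinearity has the absorbing sign, and the energy
$$
E(u)=\frac12\int|\nabla^mu|^2dx+\frac1{p+1}\int|u|^{p+1}dx
$$
is strictly convex. If $\Omega$ and $f$ are bounded, then (\ref{eq:E}) has exactly one weak
solution in $H^m_0\cap L^{p+1}(\Omega)$, namely the minimizer of $E(u)-\int fu$. Problem
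(\ref{eq:P}) defines a contraction semigroup in $L^2$. Our aim is to decide whether smooth
data always produce bounded, hence classical, solutions.

When $f=0$, both equations are invariant under
$u\mapsto r^\gamma u(r^{2m}t,rx)$, and this scaling multiplies the energy by $r^{-\delta}$,
where
\begin{equation}\label{eq:gd}
\gamma=\frac{2m}{p-1}~,\qquad \delta=n-2m-2\gamma.
\end{equation}
From now on we assume that $\delta>0$. This is the supercritical case $n>2m$,
$p>\frac{n+2m}{n-2m}$.

For $m=1$ the maximum principle gives boundedness for every $p$. For $m=2$, Tomi \cite{To}
obtained classical solutions of the elliptic problem for monotone nonlinearities with no
growth restriction. For general $m$, the regularity results of von Wahl \cite{vW} and
Luckhaus \cite{Lu} reach the critical exponent. Grunau and Sweers \cite{GS} allow faster
growth on one side only, which does not cover supercritical powers. Solutions of
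(\ref{eq:P}) remain bounded in the subcritical range, see Chaves and Galaktionov \cite{CG}.
The supercritical case is discussed as an open problem by Galaktionov \cite{Ga}, together
with the defocusing Schr\"odinger and wave equations. To the best of our knowledge, neither
a singular weak solution of (\ref{eq:E}) with smooth $f$ nor a blowing up solution of
(\ref{eq:P}) was known, for any $m$, $n$ and $p$.

Our first theorem shows that Tomi's result does not extend to any higher order. We call
{\em oscillating solution} a weak solution of (\ref{eq:E}) in $\R^n$, with $f=0$, of the form
\begin{equation}\label{eq:U}
U(x)=|x|^{-\gamma}w(-\log|x|)~,\qquad w\in C^{2m}(\R)\textrm{ periodic},\quad w\not\equiv0.
\end{equation}

\begin{Theorem}\label{T:singular}
Let $m\ge3$, $p>1$ and $n\ge\frac{60\,mp}{p-1}$. Then there exists an oscillating solution.
Moreover, for every bounded domain $\Omega\subset\R^n$ there is $f\in C^\infty_c(\Omega)$ such
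that the unique solution $u\in H^m_0\cap L^{p+1}(\Omega)$ of (\ref{eq:E}) is unbounded near an
interior point. In particular, the Dirichlet problem has no classical solution.
\end{Theorem}

Next we prove that any oscillating solution forces the flow to create singularities out of
smooth data.

\begin{Theorem}\label{T:blowup}
Assume that an oscillating solution exists, as is the case if $m\ge3$, $p>1$ and
$n\ge\frac{60\,mp}{p-1}$. Then there is a radial function $u_0\in C^\infty_c(\R^n)$ such that the
classical solution of (\ref{eq:P}) has a finite maximal existence time $T^*$, and
$\|u(t)\|_\infty\to\infty$ as $t\to T^*$.
\end{Theorem}

For instance, the equation $u_t=\Delta^3u-u^3$ has blowing up solutions in $\R^n$ if $n\ge270$.
Blow-up in spite of a defocusing sign is known for certain wave systems (Tao \cite{Ta}), and for
complex valued solutions of the Schr\"odinger equation (Merle, Rapha\"el, Rodnianski and Szeftel
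\cite{MRRS}) and of the wave equation (Shao, Wei and Zhang \cite{SWZ}). The mechanism here is
different, and it acts on a real, scalar, dissipative equation.

A restriction on the dimension is really needed, and the right one is not given by the Sobolev
exponent. We put $a_j=\gamma+2j$ and
\begin{equation}\label{eq:Theta}
\Theta(\xi)=\sum_{j=0}^{m-1}\left(\arctan\frac{\xi}{a_j}-\arctan\frac{\xi}{a_j+\delta}\right),
\qquad\Theta^*=\max_{\xi>0}\Theta(\xi).
\end{equation}

\begin{Theorem}\label{T:regular}
If $\Theta^*<\pi$ and $f\in L^\infty_\loc(\Omega)$, then every real or complex valued weak
solution of (\ref{eq:E}) is locally bounded. If $\Theta^*\ge\pi$, then (\ref{eq:E}) with $f=0$
has a complex valued weak solution which is not locally bounded.
\end{Theorem}

Since $\Theta^*<m\pi/2$, the first alternative always occurs if $m\le2$. It also occurs for all
$m$ and $p$ if $n\le 2m+4$, see Lemma \ref{L:upper}. For the cubic equation of large order, our
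results give the exact threshold for real solutions as well.

\begin{Theorem}\label{T:cubic}
Let $p=3$ and $n>4m$.
\begin{itemize}
\item[$(i)$] If $n\le4m+12$, then all weak solutions of (\ref{eq:E}) with $f\in L^\infty_\loc$
are locally bounded.
\item[$(ii)$] There exists $m_0$ such that the conclusions of Theorems \ref{T:singular} and
\ref{T:blowup} hold whenever $m\ge m_0$ and $n\ge4m+13$.
\end{itemize}
\end{Theorem}

We start from an idea of Caldiroli and Musina \cite{CM}. They move a dilation invariant fourth
order problem to a cylinder by the Emden-Fowler transform, and they observe that the resulting
operator can resonate with a sign changing mode, so that nonlinear extremals lose positivity.
In \cite{CM} the mode is an eigenfunction on the sphere. Here it is an oscillation along the axis
of the cylinder. Indeed $\Theta$ is the argument of the symbol of the transformed operator, and at
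a frequency where $\Theta=\pi$ the polyharmonic term can balance the absorption.

The loss of weighted positivity of $(-\Delta)^m$ in high dimensions is a known obstacle in the
linear theory on rough domains. We refer to Maz'ya \cite{Ma02}, and to \cite{Li} for recent
counterexamples in that setting. Let us also recall Maz'ya's singular solutions of higher order
equations with analytic coefficients \cite{Ma68}, in which the nonlinearity affects the principal
part.

In Section \ref{S:EF} we compute and estimate the symbol. In Section \ref{S:BR} we construct
oscillating solutions, and in Section \ref{S:BU} we prove Theorem \ref{T:blowup}. Theorems
\ref{T:regular} and \ref{T:cubic} are proved in Section \ref{S:reg}. We do not settle problem
(\ref{eq:P}) for $m=2$. This and other questions are listed in the Appendix.

\section{The Emden-Fowler transform}\label{S:EF}

In this section we rewrite the equation on the cylinder $\Z=\R\times\S^{n-1}$. We set
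$g(u)=|u|^{p-1}u$ and
\begin{equation}\label{eq:EF}
u(x)=|x|^{-\gamma}w(s,\sigma)~,\qquad s=-\log|x|~,\quad\sigma=\frac{x}{|x|}.
\end{equation}
Then $(-\Delta)^mu=|x|^{-\gamma-2m}\mathcal Pw$, where $\mathcal P$ is an operator of order $2m$,
polynomial in $\partial_s$ and $\Delta_\sigma$. Since $\gamma+2m=\gamma p$, equation (\ref{eq:E})
with $f=0$ becomes, away from the origin,
\begin{equation}\label{eq:cyl}
\mathcal Pw+g(w)=0\quad\textrm{in }\Z.
\end{equation}
If $Y_\ell$ is a spherical harmonic of degree $\ell$, then
$$
-\Delta(|x|^\nu Y_\ell)=(\ell-\nu)(\nu+\ell+n-2)|x|^{\nu-2}Y_\ell.
$$
We apply this formula $m$ times, starting from $\nu=-\gamma-z$, and reorder the factors. We find
$\mathcal P(e^{zs}Y_\ell)=P_\ell(z)e^{zs}Y_\ell$, where
$$
P_\ell(z)=\prod_{j=0}^{m-1}(a_j+\ell+z)(a_j+\delta+\ell-z).
$$
For real $\xi$, the modulus $|P_\ell(i\xi)|$ is comparable with $(1+\ell^2+\xi^2)^m$, and
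\begin{equation}\label{eq:phase}
\frac{P_\ell(i\xi)}{|P_\ell(i\xi)|}=e^{i\Theta_\ell(\xi)},\qquad
\Theta_\ell(\xi)=\sum_{j=0}^{m-1}\arctan\frac{\delta\xi}{(a_j+\ell)(a_j+\delta+\ell)+\xi^2}.
\end{equation}
Thus $0<\Theta_\ell\le\Theta_0=\Theta$ on $(0,\infty)$, and $\Theta(\xi)\to0$ both as $\xi\to0$ and
as $\xi\to\infty$.

We write $P=P_0$. The effect of higher harmonics will be measured by
$$
\eps(\xi)=2\sum_{k=3,5,7,\dots}k\,r_k(\xi)~,\qquad r_k(\xi)=\left|\frac{P(i\xi)}{P(ik\xi)}\right|.
$$
Observe that $r_k(\xi)^2$ is the product of the $2m$ factors
\begin{equation}\label{eq:factor}
\frac{c^2+\xi^2}{c^2+k^2\xi^2}~,\qquad c=a_j\ \textrm{ or }\ c=a_j+\delta.
\end{equation}
Each of them is smaller than $1$, increasing in $c$ and decreasing in $\xi>0$.

\begin{Lemma}\label{L:upper}
One has $\Theta^*<\pi$ if $\delta\le4$, and also if $p=3$ and $\delta\le12$.
\end{Lemma}

\proof
Let $\delta\le2k$ with $k$ an integer, and put $F_j=\arctan\frac{\xi}{\gamma+2j}$. The sum in
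(\ref{eq:Theta}) increases with $\delta$. Hence, for $\xi>0$,
$$
\Theta(\xi)\le\sum_{j=0}^{m-1}(F_j-F_{j+k})=\sum_{j=0}^{k-1}(F_j-F_{j+m})
\le\sum_{j=0}^{k-1}\arcsin\frac{m}{m+\gamma+2j}.
$$
Here we used that the maximum of $\arctan\frac\xi a-\arctan\frac\xi b$ is
$\arcsin\frac{b-a}{b+a}$ if $0<a<b$. For $k=2$ the last sum is smaller than $\pi$. If $p=3$ then
$\gamma=m$, so the first term equals $\pi/6$ and the others are smaller. Thus $k=6$ is allowed.
\QED

\begin{Lemma}\label{L:lower}
Assume either that $m\ge3$ and $n\ge\frac{60\,mp}{p-1}$, or that $p=3$, $n\ge4m+13$ and $m$ is
larger than a suitable absolute constant. Then there exists $\xi_0>0$ such that
\begin{equation}\label{eq:cond}
\eps(\xi_0)\le\frac15\qquad\textit{and}\qquad\Theta(\xi_0)\ge\pi+2\eps(\xi_0).
\end{equation}
\end{Lemma}

\proof
In the first case $\gamma+2m\le n/30$, and we take $\xi_0=n/3$. Since
$a_j+\delta=n-2m-\gamma+2j$, we have
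$$
a_j\le0.1\,\xi_0~,\qquad2.9\,\xi_0\le a_j+\delta\le3\,\xi_0.
$$
Each term in (\ref{eq:Theta}) is therefore at least $\arctan2.9-\arctan0.1>1.13$, and
$\Theta(\xi_0)>3.39$. From (\ref{eq:factor}) and $m\ge3$ we get
$$
k\,r_k(\xi_0)\le\frac1{k^2}\left(\frac{10.1}{9+k^2}\right)^{3/2}.
$$
The right hand side is less than $0.047$ for $k=3$ and less than $0.007$ for $k=5$. Its sum over
odd $k\ge7$ is at most $10.1^{3/2}(7^{-5}+\frac18\,7^{-4})<0.004$. Hence $\eps(\xi_0)<0.12$, and
(\ref{eq:cond}) follows from $\pi+0.24<3.39$.

In the second case $a_j=m+2j\le3m$ and $\delta\ge13$. We take $\xi_0=\sqrt3\,m$. Keeping only the
factors with $c=a_j$ in (\ref{eq:factor}), we obtain
$$
\eps(\xi_0)\le2\sum_{k\ge3}k\left(\frac4{3+k^2}\right)^{m/2}\to0\quad\textrm{as }m\to\infty.
$$
Moreover $\Theta(\xi_0)$ is not smaller than its value for $\delta=13$. By (\ref{eq:phase}), this
value is a Riemann sum up to an error $O(1/m)$, and it converges to
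$$
\int_0^1\frac{13\sqrt3}{(1+2y)^2+3}\,dy=\frac{13}{12}\,\pi.
$$
Both bounds are independent of $n$, and (\ref{eq:cond}) holds for large $m$.
\QED

\section{Breaking regularity}\label{S:BR}

In this section we look for solutions of (\ref{eq:cyl}) that depend only on $s$ and are close to
a pure harmonic. This is the method of harmonic balance, whose justification by fixed point
arguments is classical in control theory, see \cite{BF}. The estimates below are uniform in $p$.

\begin{Proposition}\label{P:periodic}
If (\ref{eq:cond}) holds for some $\xi_0>0$, then there exists an oscillating solution.
\end{Proposition}

\proof
Put $\eps=\eps(\xi_0)$ and fix $\xi_1>\xi_0$ with $\Theta(\xi_1)\le\pi-2\eps$. Let
$I=[\xi_0,\xi_1]$, and let $K$ be the set of real functions
$$
\f(\tau)=\sum_{k\textrm{ odd},\ |k|\ge3}\f_ke^{ik\tau}\qquad\textrm{with }|\f_k|\le r_{|k|}(\xi_0).
$$
It is a convex and compact set of $2\pi$-periodic functions in the $C^1$ norm. Its elements satisfy
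$|\f'|\le\eps$ and $|\f|\le\eps/3$.

We denote by $\langle\cdot\rangle$ the mean over a period. Given $\f\in K$ we set
$$
W=\cos\tau+\f~,\qquad G_k=\langle g(W)e^{-ik\tau}\rangle~,\qquad\mu=\langle|W|^p\rangle>0.
$$
Then $|G_k|\le\mu$, and $G_k=0$ for even $k$ because $W(\tau+\pi)=-W(\tau)$. H\"older's inequality
gives $\langle|W|^{p+1}\rangle\ge\mu\langle|W|\rangle$. Therefore
$$
\Re G_1=\langle g(W)(W-\f)\rangle\ge\mu\left(\frac2\pi-\frac{2\eps}3\right)\ge\frac\mu2.
$$
Since $g(W)W'$ has zero mean, we also have
$$
|\Im G_1|=|\langle g(W)(W'-\f')\rangle|\le\eps\mu.
$$
Thus the principal argument of $G_1$ satisfies $|\arg G_1|\le2\eps$.

We define a map $(\f,\xi)\mapsto(\tilde\f,\tilde\xi)$ on $K\times I$ as follows. We put
$$
\tilde\f_k=-\frac{|P(i\xi)|}{2|G_1|}\,\frac{G_k}{P(ik\xi)}\qquad(k\textrm{ odd},\ |k|\ge3),
$$
and we let $\tilde\xi$ be the point of $I$ closest to $\xi+d$, where
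$d=\Theta(\xi)-\pi-\arg G_1$. The function $\tilde\f$ is real, and
$|\tilde\f_k|\le r_{|k|}(\xi)\le r_{|k|}(\xi_0)$. Hence the map sends $K\times I$ continuously into
itself, and it has a fixed point $(\f,\xi)$ by Schauder's theorem.

We have $d\ge0$ if $\xi=\xi_0$ and $d\le0$ if $\xi=\xi_1$. Consequently $d=0$ at the fixed point,
that is, $P(i\xi)=-|P(i\xi)|G_1/|G_1|$. Define $c>0$ by $c^{p-1}=|P(i\xi)|/(2|G_1|)$. The Fourier
coefficients $W_k$ of $W$ satisfy
$$
P(ik\xi)W_k+c^{p-1}G_k=0\qquad\textrm{for every integer }k.
$$
Indeed, for $k=\pm1$ this follows from $d=0$ and $W_{\pm1}=1/2$. For the other odd $k$ it is the
equality $\tilde\f=\f$, and for even $k$ both terms vanish. Thus $w(s)=cW(\xi s)$ is a nontrivial
periodic solution of $P(\partial_s)w+g(w)=0$ in the sense of distributions, and so $w\in C^{2m}$.

The function $U$ in (\ref{eq:U}) solves the equation in $\R^n\setminus\{0\}$, and
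$|\nabla^kU|\le C|x|^{-\gamma-k}$ for $k\le2m$. Since
$$
\gamma+2m<2(\gamma+m)=\gamma(p+1)=n-\delta<n,
$$
it belongs to $W^{2m,1}_\loc\cap H^m_\loc\cap L^{p+1}_\loc(\R^n)$. Hence it is a weak solution in the
whole space.
\QED

\subsection{Proof of Theorem \ref{T:singular}}\label{SS:singular}
Lemma \ref{L:lower} and Proposition \ref{P:periodic} provide an oscillating solution $U$. We may
assume that $0\in\Omega$. Choose $0<r_1<r_2$ such that $\overline B_{r_2}\subset\Omega$ and $U\ne0$
on the annulus $r_1\le|x|\le r_2$. Then $U$ is smooth near this annulus. Take a smooth function
$\zeta$ which equals $1$ on $B_{r_1}$, is positive in $B_{r_2}$, vanishes outside $B_{r_2}$, and
coincides with $\exp(-1/(r_2-|x|))$ for $|x|$ slightly smaller than $r_2$. Since $\zeta^p$ is smooth
too,
$$
f:=(-\Delta)^m(\zeta U)+\zeta^pg(U)\in C^\infty_c(\Omega).
$$
The unique solution in $H^m_0\cap L^{p+1}(\Omega)$ is $\zeta U$, which is unbounded near the origin.
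\QED

\section{Blow-up}\label{S:BU}

In this section $U$ is an oscillating solution. We fix $\rho\in(0,1)$ such that $-\log\rho$ is a
period of $w$. Thus $DU=U$, where
$$
(Dv)(x)=\rho^\gamma v(\rho x).
$$
We want a smooth datum whose solution approaches $U$ on smaller and smaller scales as $t\to1$.
Finite dimensional shooting near a singular steady state goes back to Herrero and Vel\'azquez
\cite{HV}, who dealt with the focusing heat equation. In our case the monotonicity of $g$ makes the
flow differentiable at $U$ in a weighted $L^2$ space, so that no description of the solution near
the singularity is needed.

\subsection{The renormalized flow}

For $b\ge1$ we put $\omega_b(x)=\exp(-b\sqrt{1+|x|^2})$. We let $H_b$ and $H^m_b$ be the Hilbert
spaces defined by the norms
$$
\|v\|_b^2=\int\omega_b^2v^2dx~,\qquad\|v\|_{m,b}^2=\sum_{k=0}^m\int\omega_b^2|\nabla^kv|^2dx.
$$
By the Rellich theorem, $H^m_1$ is compactly embedded into $H_b$ if $b>1$.

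The form $\int\nabla^mu\cdot\nabla^m(\omega_b^2v)$ is bounded on $H^m_b$ and satisfies a G\aa rding
inequality, by Lemma \ref{L:Garding}. Hence the monotonicity method (\cite{Lio}, Chapter 2,
Section 1) applies, with pivot space $H_1$. For every $u_0\in H_1$ it gives a unique global
distributional solution $u(t)=S(t)u_0$ of (\ref{eq:P}) such that, for all $T>0$,
\begin{equation}\label{eq:class}
u\in C([0,T];H_1)\cap L^2(0,T;H^m_1)~,\qquad\int_0^T\!\!\int\omega_1^2|u|^{p+1}dx\,dt<\infty.
\end{equation}
For every $b\ge1$, the difference $v=u-\tilde u$ of two such solutions satisfies
\begin{equation}\label{eq:diff}
\frac12\frac d{dt}\|v\|_b^2+c_b\|v\|_{m,b}^2+\int\omega_b^2\,(g(u)-g(\tilde u))\,v\,dx
\le C_b\|v\|_b^2.
\end{equation}
The integral is nonnegative, so $S(t)$ is Lipschitz continuous on $H_1$. By uniqueness, $S(t)U=U$
and $S(t)$ preserves radial symmetry.

The operator $D$ is bounded from $H_{1/\rho}$, and a fortiori from $H_1$, into $H_1$. In the same
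way, $u\mapsto\rho^\gamma u(\rho^{2m}t,\rho x)$ preserves the class (\ref{eq:class}). Therefore
$S(t)D=DS(\rho^{2m}t)$. We set
$$
t_1=1-\rho^{2m}~,\qquad R=DS(t_1)\colon H_1\to H_1.
$$
The map $R$ is continuous, $R(U)=U$, and its iterates are given by
\begin{equation}\label{eq:iterates}
(R^ju_0)(x)=\rho^{j\gamma}\,u(1-\rho^{2mj},\rho^jx)~,\qquad u(t)=S(t)u_0.
\end{equation}

Now put $V=p|U|^{p-1}$. We have $0\le V\le C|x|^{-2m}$ and $n>2m$. The Hardy-Rellich inequality,
applied to $\omega_bv$, gives $\int\omega_b^2Vv^2\le C\|v\|_{m,b}^2$. Thus for $\f\in H_1$ the linear
problem
$$
v_t+(-\Delta)^mv+Vv=0~,\qquad v(0)=\f
$$
has a unique solution $v(t)=L(t)\f$ in $L^2(0,1;H^m_1)$. It belongs to $C([0,1];H_1)$, and it
satisfies (\ref{eq:diff}) with $Vv$ in place of $g(u)-g(\tilde u)$.

\begin{Lemma}\label{L:derivative}
The operator $A=DL(t_1)$ is compact on $H_1$, and
$$
\|R(U+v)-U-Av\|_1=o(\|v\|_1)\qquad\textit{as }\|v\|_1\to0.
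$$
\end{Lemma}

\proof
Let $b=1/\rho$, let $\f_h\weak\f$ weakly in $H_1$ and let $\eta_h\to0^+$. Put
$$
u_h(t)=S(t)(U+\eta_h\f_h)~,\qquad v_h=\frac{u_h-U}{\eta_h}.
$$
Bounded sequences in $H_1$ have weakly convergent subsequences. Hence it is enough to prove that
both $v_h(t_1)$ and $L(t_1)\f_h$ converge to $L(t_1)\f$ strongly in $H_b$.

We first identify the weak limit. The function $v_h$ solves
$$
\partial_tv_h+(-\Delta)^mv_h+V_hv_h=0~,\qquad V_h=\int_0^1g'(U+y(u_h-U))\,dy\ge0.
$$
By (\ref{eq:diff}), $v_h$ is bounded in $C([0,1];H_1)\cap L^2(0,1;H^m_1)$, and $\sqrt{V_h}\,v_h$ is
bounded in $L^2(0,1;H_1)$. Let $Q=(0,1)\times B$, where $B$ is any ball. Since
$$
2^{1-p}|u_h-U|^{p+1}\le(g(u_h)-g(U))(u_h-U)=\eta_h^2V_hv_h^2,
$$
we have $u_h\to U$ in $L^{p+1}(Q)$. It follows that $V_h\to V$ in $L^1(Q)$, and so
$\sqrt{V_h}\to\sqrt V$ in $L^2(Q)$.

Let $v$ be the weak limit in $L^2(0,1;H^m_1)$ of a subsequence of $v_h$. Then
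$\sqrt{V_h}\,v_h\weak\sqrt V\,v$ in $L^2(Q)$, since this sequence is bounded and converges in the
sense of distributions. Multiplying once more by $\sqrt{V_h}$, we get $V_hv_h\weak Vv$ in $L^1(Q)$.
We can thus pass to the limit in
$$
\int v_h(t)\psi=\int\f_h\psi-\int_0^t\!\!\int(\nabla^mv_h\cdot\nabla^m\psi+V_hv_h\psi)~,
\qquad\psi\in C^\infty_c(\R^n).
$$
We find that $v(t)=L(t)\f$. As the limit is unique, the whole sequence satisfies
\begin{equation}\label{eq:weak}
v_h(t)\weak v(t)\quad\textrm{weakly in $H_1$, for every $t\in[0,1]$.}
\end{equation}

To prove strong convergence, we pass to a subsequence along which $\|v_h(t_1)\|_b$ tends to its
upper limit $\Lambda$. By Fatou's lemma, $\liminf_h\|v_h(t)\|_{m,1}<\infty$ for almost every
$t<t_1$. For such $t$, the compact embedding and (\ref{eq:weak}) give a further subsequence with
$v_h(t)\to v(t)$ in $H_b$. Then (\ref{eq:diff}) yields
$$
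\Lambda\le e^{C_b(t_1-t)}\|v(t)\|_b.
$$
Letting $t\to t_1$ we obtain $\Lambda\le\|v(t_1)\|_b$. Together with (\ref{eq:weak}), this shows
that $v_h(t_1)\to v(t_1)$ in $H_b$.

The same argument with $V_h=V$ applies to $L(t)\f_h$.
\QED

\subsection{A shooting lemma}

The next lemma is a topological variant of the Lyapunov-Perron construction. It requires
differentiability at one point only, and no information on the eigenvalues.

\begin{Lemma}\label{L:shooting}
Let $H$ be a real Banach space and let $\mathcal D$ be a dense linear subspace. Let
$R\colon H\to H$ be continuous. Assume that $R(U)=U$ and that $R$ has a compact Fr\'echet derivative
$A$ at $U$. Then there exists $u_0\in\mathcal D$ such that $R^ju_0\to U$.
\end{Lemma}

\proof
Since $A$ is compact, we can fix $\theta\in(0,1)$ such that its complex spectrum does not meet the
circle of radius $\theta$. Let $H=X\oplus Y$ be the real invariant splitting corresponding to the
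parts of the spectrum outside and inside this circle. Then $\dim X<\infty$. Let $\Pi$ be the
projection on $X$ along $Y$. There are $\eta>0$ and an equivalent norm such that, for $x\in X$ and
$y\in Y$,
$$
\|x+y\|=\max\{\|x\|,\|y\|\}~,\quad\|Ax\|\ge(\theta+\eta)\|x\|~,\quad\|Ay\|\le(\theta-\eta)\|y\|.
$$
Put $N(v)=R(U+v)-U-Av$, and fix $r>0$ such that $\|N(v)\|\le\eta\|v\|$ for $\|v\|\le r$.

The subspace $\Pi\mathcal D$ is dense in $X$, hence it equals $X$. Let $J\colon X\to\mathcal D$ be a
linear right inverse of $\Pi$. If $v\in H$ and $d\in\mathcal D$ is close to $v$, then $d+J\Pi(v-d)$
belongs to $\mathcal D$, is close to $v$, and has the same projection as $v$. Applying this remark
to $U$ and to a basis of $X$, we obtain an affine map $y_0\colon X\to Y$ such that
$$
\iota(x):=U+x+y_0(x)\in\mathcal D~,\qquad\|y_0(x)\|\le r\quad\textrm{if }\|x\|\le r.
$$

Fix $k\ge1$, and consider the compact convex set of all $(x_0,\dots,x_k)\in X^{k+1}$ with
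$\|x_j\|\le r\theta^j$. For such a point we define
\begin{align*}
y_0&=y_0(x_0),&y_{j+1}&=Ay_j+(I-\Pi)N(x_j+y_j),\\
\tilde x_k&=0,&\tilde x_j&=(A|_X)^{-1}\big(x_{j+1}-\Pi N(x_j+y_j)\big)\qquad(0\le j<k).
\end{align*}
By induction $\|y_j\|\le r\theta^j$, and then $\|\tilde x_j\|\le r\theta^j$. Brouwer's theorem gives a
fixed point of $(x_j)\mapsto(\tilde x_j)$. At this point $v_j=x_j+y_j$ satisfies
$v_{j+1}=Av_j+N(v_j)$, that is, $U+v_j=R^j\iota(x_0)$ for $j\le k$. Therefore the nested compact sets
$$
\{x\in X~:~\|R^j\iota(x)-U\|\le r\theta^j\ \textrm{ for }0\le j\le k\}
$$
are not empty. We take $u_0=\iota(x)$, with $x$ in their intersection.
\QED

\subsection{Proof of Theorem \ref{T:blowup}}
By Lemma \ref{L:derivative} we can use Lemma \ref{L:shooting} in the space of radial functions in
$H_1$, with $\mathcal D$ the radial functions in $C^\infty_c(\R^n)$. We find $u_0\in\mathcal D$ such
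that $R^ju_0\to U$ in $H_1$.

The $L^1$ norm of the kernel of $e^{-t(-\Delta)^m}$ is finite and independent of $t$. Hence the
contraction principle in $L^2\cap L^\infty$ gives a classical solution $u$ on a maximal interval
$[0,T^*)$. The local existence time depends only on the $L^\infty$ norm of the datum, so that
$\|u(t)\|_\infty\to\infty$ as $t\to T^*$ if $T^*<\infty$. For $T<T^*$ this solution belongs to the class
(\ref{eq:class}), and thus $u(t)=S(t)u_0$.

If $T^*>1$, then $u$ is bounded on $[0,1]\times\R^n$, and (\ref{eq:iterates}) gives $R^ju_0\to0$
uniformly. This is impossible because $U\ne0$. Hence $T^*\le1$.
\QED

\begin{Remark}
The data $r^\gamma u_0(rx)$ lead to blow-up for every $r>0$. They tend to $0$ in $H^m\cap L^{p+1}$ as
$r\to\infty$, and in $L^\infty$ as $r\to0$.
\end{Remark}

\section{Regularity}\label{S:reg}

In this section functions may be complex valued. We begin with two local estimates. Let $u$ be a
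weak solution of (\ref{eq:E}), with $f$ locally bounded. By mollification, compactly supported
functions in $H^m\cap L^{p+1}$ are admissible test functions. Let $\zeta$ be a cut-off function and
let $N>m$ be an integer. Testing with $\zeta^{2N}\overline u$ and using Lemma \ref{L:Garding}, we get
$$
\int\zeta^{2N}\left(|\nabla^mu|^2+|u|^{p+1}\right)\le C\int\zeta^{2N-2m}\left(|u|^2+|f|^2\right).
$$
After rescaling, for concentric balls compactly contained in $\Omega$ this gives
\begin{equation}\label{eq:Cacc}
\int_{B_{r/2}}\left(|\nabla^mu|^2+|u|^{p+1}\right)\le C\int_{B_r}\left(r^{-2m}|u|^2+r^{2m}|f|^2\right).
\end{equation}
If $N$ is large, then $\zeta^{2N-2m}|u|^2\le(\zeta^{2N}|u|^{p+1})^{2/(p+1)}$, and this term can be
absorbed, as in Bernis \cite{Be}. Thus every weak solution in $B_2$ with $|f|\le1$ satisfies
\begin{equation}\label{eq:universal}
\|u\|_{H^m(B_1)}+\|u\|_{L^{p+1}(B_1)}\le C(m,n,p).
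\end{equation}

\subsection{A Liouville theorem}

Testing (\ref{eq:cyl}) with $w$ itself would require $\Theta^*<\pi/2$. To reach $\pi$ we use a
multiplier of the kind introduced by Zames and Falb \cite{ZF} for feedback systems with a monotone
nonlinearity.

\begin{Proposition}\label{P:Liouville}
If $\Theta^*<\pi$, then the only weak solution of (\ref{eq:E}) in $\R^n$ with $f=0$ is $u=0$.
\end{Proposition}

\proof
Define $w$ by (\ref{eq:EF}). Estimate (\ref{eq:universal}) holds for $r^\gamma u(rx)$, for all $r>0$.
Hence the $H^m$ and $L^{p+1}$ norms of $w$ on $(s,s+1)\times\S^{n-1}$ are bounded uniformly in
$s\in\R$.

For $\lambda>1$ we introduce the operator
$$
(Mv)(s,\sigma)=v(s,\sigma)-(\lambda-\lambda^{-1})\int_0^\infty e^{-\lambda t}v(s-t,\sigma)\,dt,
$$
which is bounded on $H^m(\Z)$ and on $L^{p+1}(\Z)$. Its symbol $(\lambda^{-1}+i\xi)/(\lambda+i\xi)$
has modulus at least $\lambda^{-2}$, and argument
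$$
\psi_\lambda(\xi)=\arctan(\lambda\xi)-\arctan(\xi/\lambda).
$$
On $[0,\infty)$ we have $0\le\psi_\lambda\le\max\psi_\lambda<\pi/2$. Moreover $\psi_\lambda\to\pi/2$ as
$\lambda\to\infty$, uniformly on the compact set $\{\Theta\ge\pi/4\}\subset(0,\infty)$. Since
$0\le\Theta_\ell\le\Theta\le\Theta^*<\pi$ on $[0,\infty)$, and $\Theta_\ell$, $\psi_\lambda$ are odd, we
can fix $\lambda$ so large that
$$
\sup_{\ell\ge0,\ \xi\in\R}|\Theta_\ell(\xi)-\psi_\lambda(\xi)|<\frac\pi2.
$$
We expand in spherical harmonics and use Plancherel's theorem in $s$. With $(\cdot,\cdot)$ the
extension of the $L^2(\Z)$ product, we find $c>0$ such that
\begin{equation}\label{eq:coercive}
\Re(\mathcal Pv,Mv)\ge c\|v\|_{H^m(\Z)}^2\qquad\textrm{for all }v\in H^m(\Z).
\end{equation}

Now let $0<\eta<1/\lambda$, $\chi(s)=\exp(-\eta\sqrt{1+s^2})$ and $v=\chi w$. Then
$v\in H^m\cap L^{p+1}(\Z)$. We multiply (\ref{eq:cyl}) by $\chi$ and test with $Mv$, obtaining
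\begin{equation}\label{eq:tested}
\Re(\chi\mathcal P(\chi^{-1}v),Mv)+\Re(\chi g(w),Mv)=0.
\end{equation}
The coefficients of $\chi\mathcal P\chi^{-1}-\mathcal P$ are $O(\eta)$ together with their
derivatives. Hence the norm of this operator from $H^m(\Z)$ to $H^{-m}(\Z)$ is $O(\eta)$. By
(\ref{eq:coercive}), the first term in (\ref{eq:tested}) is at least $\frac c2\|v\|^2_{H^m(\Z)}$ if
$\eta$ is small.

To deal with the second term we put $F=\chi^{2/(p+1)}|w|$. Since $\chi(s-t)\le e^{\eta t}\chi(s)$ for
$t\ge0$, we have
$$
\chi(s)\chi(s-t)\,|w(s,\sigma)|^p\,|w(s-t,\sigma)|\le e^{\eta t}F(s,\sigma)^pF(s-t,\sigma).
$$
H\"older's inequality then gives
$$
\Re(\chi g(w),Mv)\ge\left(1-\frac{\lambda-\lambda^{-1}}{\lambda-\eta}\right)\int_\Z F^{p+1}\ge0.
$$
Thus (\ref{eq:tested}) implies that $v=0$.
\QED

\subsection{Proof of Theorem \ref{T:regular}}
If $\Theta^*\ge\pi$, then $\Theta(\xi)=\pi$ for some $\xi>0$, so that $P(i\xi)<0$. The function
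$$
u(x)=|P(i\xi)|^{\frac1{p-1}}\,|x|^{-\gamma-i\xi}
$$
solves the equation away from the origin. It is a weak solution in $\R^n$, by the last step in the
proof of Proposition \ref{P:periodic}.

Assume now that $\Theta^*<\pi$. Let $u$ be a weak solution, and fix a closed ball $K\subset\Omega$.

\medskip\noindent
{\bf Step 1.} {\em If $x_h\in K$ and $r_h\to0$, then $u_h(x):=r_h^\gamma u(x_h+r_hx)$ tends to $0$
in $L^p(B_1)$.}

The functions $u_h$ solve (\ref{eq:E}) on balls exhausting $\R^n$, with right hand sides that tend to
$0$ uniformly. By (\ref{eq:universal}) they are bounded in $H^m_\loc\cap L^{p+1}_\loc$. Hence they
are relatively compact in $L^p_\loc$, and every limit is an entire weak solution with $f=0$. The
claim follows from Proposition \ref{P:Liouville}.

\medskip\noindent
{\bf Step 2.} {\em Let $\alpha>0$. Then, uniformly for $x\in K$ and $r$ small,}
$$
\Phi(x,r):=1+\left(r^{-n}\int_{B_r(x)}|u|^2\right)^{1/2}\le Cr^{-\alpha}.
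$$
By interior estimates there is $C_0$ such that every polyharmonic function $v$ with
$\|v\|_{L^2(B_{1/2})}\le1$ satisfies $\theta^{-n}\int_{B_\theta}|v|^2\le C_0^2$ for all
$\theta\le1/4$. Fix $\theta\le1/4$ with $\theta^{-\alpha}>C_0+1$. By iteration, it is enough to prove
that
$$
\Phi(x,\theta r)\le\theta^{-\alpha}\Phi(x,r)\qquad\textrm{for all $x\in K$ and all small $r$.}
$$
Suppose that this fails along $x_h\in K$ and $r_h\to0$. The functions
$v_h(x)=u(x_h+r_hx)/\Phi(x_h,r_h)$ satisfy $\|v_h\|_{L^2(B_1)}\le1$ and
$$
(-\Delta)^mv_h+V_hv_h\to0\quad\textrm{uniformly in }B_1,\qquad V_h=|u_h|^{p-1}.
$$
By (\ref{eq:Cacc}), $v_h$ is bounded in $H^m(B_{1/2})$ and $\sqrt{V_h}\,v_h$ is bounded in
$L^2(B_{1/2})$. By Step 1, $V_h\to0$ in $L^1(B_1)$, and hence $V_hv_h\to0$ in $L^1(B_{1/2})$. Thus a
subsequence of $v_h$ converges in $L^2(B_{1/2})$ to a polyharmonic function. Along this subsequence
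$$
\limsup_{h\to\infty}\frac{\Phi(x_h,\theta r_h)}{\Phi(x_h,r_h)}\le1+C_0<\theta^{-\alpha},
$$
a contradiction.

\medskip\noindent
{\bf Step 3.} Take $\alpha<m/p$. From Step 2, (\ref{eq:Cacc}) and H\"older's inequality we infer that,
for $x\in K$ and $r$ small,
$$
\int_{B_r(x)}|u|^p\le Cr^{n-\beta}~,\qquad\beta=\frac{p\,(2m+2\alpha)}{p+1}<2m.
$$
Let $\Gamma(x)=c_{m,n}|x|^{2m-n}$ be the fundamental solution of $(-\Delta)^m$. Summing over dyadic
annuli, we see that the potential $\int_K\Gamma(x-y)(f-g(u))(y)\,dy$ is bounded on $K$. In the
interior of $K$ it differs from $u$ by a polyharmonic, hence smooth, function. Therefore $u$ is
locally bounded.
\QED

\begin{Remark}
Since $\Gamma>0$, the same representation shows that a real weak solution which is locally bounded on
one side is locally bounded, whatever $\Theta^*$ is. Thus regularity can break only together with
positivity.
\end{Remark}

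\subsection{Proof of Theorem \ref{T:cubic}}
For $p=3$ we have $\delta=n-4m$. Part $(i)$ follows from Lemma \ref{L:upper} and Theorem
\ref{T:regular}. Under the assumptions in $(ii)$, Lemma \ref{L:lower} and Proposition
\ref{P:periodic} give an oscillating solution. This is all that is needed in Subsection
\ref{SS:singular} and in Theorem \ref{T:blowup}.
\QED

\appendix
\section{Auxiliary results and open problems}\label{S:app}

We first record the standard weighted inequalities used in Sections \ref{S:BU} and \ref{S:reg}.

\begin{Lemma}\label{L:Garding}
$(i)$ Let $\zeta\in C^\infty_c(\R^n)$, $0\le\zeta\le1$, and let $N>m$ be an integer. There is $C>0$
such that, for all $v\in H^m_\loc$,
$$
\Re\int\nabla^mv\cdot\nabla^m(\zeta^{2N}\overline v)\ge\frac12\int\zeta^{2N}|\nabla^mv|^2
-C\int\zeta^{2N-2m}|v|^2.
$$
$(ii)$ For every $b\ge1$ there are $c_b,C_b>0$ such that, for all $v\in H^m_b$,
$$
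\int\nabla^mv\cdot\nabla^m(\omega_b^2v)\ge c_b\|v\|_{m,b}^2-C_b\|v\|_b^2.
$$
\end{Lemma}

\proof
By density we can take $v\in C^\infty_c(\R^n)$. Put $J_k=\|\zeta^{N-m+k}\nabla^kv\|_{L^2}$ in case
$(i)$ and $J_k=\|\omega_b\nabla^kv\|_{L^2}$ in case $(ii)$. We have
$|\nabla^k\zeta^{2N}|\le C\zeta^{2N-k}$ and $|\nabla^k\omega_b^2|\le C\omega_b^2$ for $k\le m$. By the
Leibniz rule, in both cases the left hand side is at least
$$
J_m^2-CJ_m\sum_{k<m}J_k.
$$
One integration by parts gives $J_k^2\le CJ_{k-1}(J_k+J_{k+1})$ for $0<k<m$. By induction on $k$ and
Young's inequality, $J_k\le\eta J_{k+1}+C_\eta J_0$ for every $\eta>0$. Hence
$\sum_{k<m}J_k\le\eta J_m+C_\eta J_0$ for every $\eta>0$, and both inequalities follow.
\QED

\subsection{Remarks and open problems}

We close with some questions that our arguments leave unanswered.

\medskip
i) Can solutions of (\ref{eq:P}) blow up when $m=2$? By Proposition \ref{P:Liouville} there is no
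nontrivial steady state, so a different mechanism would be needed. More generally, does
$\Theta^*<\pi$ exclude blow-up?

\medskip
ii) For real solutions there is a gap between $\Theta^*<\pi$ and (\ref{eq:cond}), which Theorem
\ref{T:cubic} closes only for $p=3$ and large $m$. The constant $60$ in Theorem \ref{T:singular} was
not optimized. What is the first dimension in which $\Delta^3u=u^3$ has a singular real weak solution?

\medskip
iii) Theorem \ref{T:regular} is an interior result. Does it hold up to a smooth boundary under
Dirichlet conditions?

\medskip
iv) The weak solution found in Section \ref{S:BU} has the profile $U$ as $t\to1$, along the scales
$\rho^j$, but it might become unbounded at an earlier time. What are the rate and the profile at the
first blow-up time?

\end{document}
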